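\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\POm}{\mathrm{P}\Omega}
\newcommand{\tG}{\widetilde G}

\begin{document}

\title[Three relations in large rank]{Presentations of Finite Simple Groups:\\ Three Relations in Large Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite quasisimple group of Lie type, over any finite field, whose rank exceeds an absolute constant. We show that:
\begin{enumerate}
\item If the Schur multiplier of $G$ is cyclic, then $G$ has a presentation with $2$ generators and $3$ relations.
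\item In all cases $2$ generators and $4$ relations suffice, and $4$ is best possible.
\item If the Schur multiplier is nontrivial, then $G$ is efficient, and it needs the same number of relations as a discrete group and as a profinite group.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines the number of relations needed to present a finite simple group of Lie type of large rank. The answer is exact when the Schur multiplier is nontrivial, and is correct to within one otherwise. Presentations are discrete unless they are called profinite. We write $M(G)$ for the Schur multiplier of $G$ and $d(G)$ for its minimal number of generators. In the next three theorems $n_0$ is an absolute constant, and the field is arbitrary.

\begin{thmA}
Let $G$ be a finite quasisimple group of Lie type of rank at least $n_0$. If $M(G)$ is cyclic, then $G$ has a presentation with $2$ generators and $3$ relations.
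\end{thmA}

\begin{thmB}
Every finite quasisimple group of Lie type of rank at least $n_0$ has a presentation with $2$ generators and at most $4$ relations. For $\POm^+(4k,q)$ with $q$ odd, no presentation has fewer.
\end{thmB}

Let $r(G)$ and $\hat r(G)$ be the least number of relations in a discrete and in a profinite presentation of $G$. For $G$ finite and perfect,
\begin{equation}\label{lower}
d(G)+d(M(G))\le \hat r(G)\le r(G);
\end{equation}
see \cite{Lub} or \cite[(1.1)]{GKKL2}. A finite group is \emph{efficient} if it has a presentation in which the relations outnumber the generators by exactly $d(M(G))$.

\begin{thmC}
Let $G$ be a finite quasisimple group of Lie type of rank at least $n_0$. If $M(G)\ne1$, then $G$ is efficient and
$$r(G)=\hat r(G)=2+d(M(G)).$$
If $M(G)=1$, then $2\le\hat r(G)\le r(G)\le 3$.
\end{thmC}

In large rank the exact formula covers $\PSL(n,q)$ when $(n,q-1)>1$, $\PSU(n,q)$ when $(n,q+1)>1$, and all simple symplectic and orthogonal groups in odd characteristic.

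Guralnick, Kantor, Kassabov and Lubotzky proved in \cite{GKKL1} that the finite simple groups, except perhaps the Ree groups ${}^2G_2(q)$, have presentations with boundedly many relations. In \cite{GKKL2} they found profinite presentations with $2$ generators and $18$ relations for all finite quasisimple groups. The best general discrete bound that we know of is the one in \cite{GKKL3}: $2$ generators and $51$ relations. The last section of \cite{GKKL2} suggests that the true bound is $4$ in both categories, and asks whether $r(G)=\hat r(G)$ for finite groups \cite[Question 13.2]{GKKL2}. Theorem B confirms the suggestion for groups of Lie type of large rank. Theorem C answers the question for these groups when the multiplier is nontrivial.

Presentations attaining the bound \eqref{lower} were known for $\PSL(2,p)$ and $\SL(2,p)$ \cite{Sun,CR}, and have been found by computer for many small groups \cite{CHRR}. Profinite results of this kind are in \cite{GKKL4}. We know of no earlier proof of efficiency for a family of simple groups of Lie type of unbounded rank.

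Two things are not proved here. Wilson \cite{Wil} conjectured that the universal cover of every finite simple group has a presentation with $2$ generators and $2$ relations; Theorem A gives one relation more. Also, we say nothing about groups of bounded rank. The constant $n_0$ is effective but very large, and we have not tried to reduce it.

The paper is organized as follows. Section \ref{strategy} describes the method, and Section \ref{prelim} collects facts about classical groups. In Section \ref{three} we write down three relations and show that they imply a long list of others. Section \ref{generators} constructs generators of the classical groups that are suited to these relations. Theorem A is proved in Section \ref{proof}, and Theorems B and C in Section \ref{last}.

Several ingredients have earlier sources. The first two relations are modelled on the two-generator presentation of the braid group \cite{Art}, and our generators use the monomial braid matrices of \cite{TYM}. Obtaining commutation from a relation between powers is a standard device for finding efficient presentations, as in \cite{CR}. Isolating an element by commutators of sparsely supported elements goes back to \cite{NN}. Gluing by the Curtis--Steinberg--Tits theorem, and combining relations that lie in commuting subgroups, are used in \cite{GKKL1,GKKL2,GKKL3}.

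\section{General Strategy and Notation}\label{strategy}

\subsection{Strategy}
Let $F$ be the free group on $\sigma$ and $t$. Define words $\sigma_j,t_j,x_i$ and subgroups $K_j$ by
\begin{equation}\label{words}
\begin{gathered}
\sigma_1=\sigma,\qquad t_1=t,\qquad \sigma_{j+1}=t_j\sigma_jt_j^{-1},\qquad t_{j+1}=\sigma_j^{-1}t_j,\\
K_j=\langle\sigma_j,t_j\rangle,\qquad x_i=t^i\sigma t^{-i}.
\end{gathered}
\end{equation}
Then $K_j=\langle\sigma_j,K_{j+1}\rangle$. We use the same symbols for the images in any quotient of $F$. The picture to keep in mind is $\sigma=(1,2)$ and $t=(1,2,\dots,n)$, where $\sigma_j=(j,j+1)$ and $t_j=(j,\dots,n)$. In a classical group the points are replaced by subspaces, and $K_j$ is the classical group on a complement to the first $j-1$ of them.

The first two relations make $\sigma$ commute with $K_3$. The third says that a certain word lies in $K_3$. Merely knowing that this word commutes with $\sigma$ produces a braid group on $N$ strands, with $N$ proportional to the rank. Using the strands, we can then read off from the third relation about $N/2$ further relations, modulo the center. This is more than enough to present the subgroup $K_N$, which has bounded rank. Gluing shows that the presented group is a central extension of the simple group. Finally, a computation with exponent sums determines the center.

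\subsection{Notation}
Groups act on the left. A \emph{space} $V$ is a finite-dimensional vector space over a finite field, either with no form (the linear case) or with a nondegenerate symplectic, hermitian or quadratic form. Quadratic forms are even-dimensional in characteristic $2$. Let $I(V)$ be the isometry group, and let $G(V)$ be its commutator subgroup. If $V=U\perp U'$, we regard $G(U)$ as a subgroup of $G(V)$ acting trivially on $U'$.

In the linear case $\perp$ denotes a specified direct sum. In that case all spaces are called hyperbolic and Witt equivalent, and ``hyperbolic plane'' means a one-dimensional space.

Call $V$ \emph{large} if $\dim V\ge16$. We use the following standard facts about large spaces; see \cite[Chapter 2]{KL} and \cite[\S6.1]{GLS}.
\begin{itemize}
\item $G(V)$ is quasisimple, and its center consists of scalars.
\item Its universal cover $\tG(V)$ is the simply connected group. This is $G(V)$ itself, except for quadratic forms in odd characteristic, where it is the spin group.
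\item If $V=U\perp U'$ with $U$ large, then $G(V)\cap I(U)=G(U)$, and $\tG(U)$ is the preimage of $G(U)$ in $\tG(V)$.
\item The order of $Z(\tG(V))$ divides $4\dim V$.
\end{itemize}
We also use that the orthogonal sum of four copies of any space is hyperbolic.

\section{Preliminaries on Classical Groups}\label{prelim}

We first record two published results.

\begin{lemma}\label{quoted}
Let $V$ be large.
\begin{enumerate}
\item $G(V)$ is generated by three elements of $2$-power order.
\item There is an absolute constant $C$ such that $G(V)$ has a presentation with at most $C$ relations on any given pair of generators.
\end{enumerate}
\end{lemma}

\begin{proof}
Every nonabelian finite simple group other than $\PSU(3,3)$ is generated by three involutions \cite{MSW}. Lifting these to $2$-elements gives (1). By \cite{GKKL3}, the groups $G(V)$ have presentations with a bounded number of relations. Passing to a prescribed generating pair costs at most two more \cite[Lemma 2.1]{GKKL1}.
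\end{proof}

\begin{lemma}\label{overlap}
If $V=U_0\perp U_1\perp U_2$ with $U_0$ large, then $G(U_0\perp U_1)$ and $G(U_0\perp U_2)$ generate $G(V)$.
\end{lemma}

\begin{proof}
A hyperbolic plane of $U_0$ determines two opposite parabolic subgroups of $G(V)$, each fixing a point or a hyperplane. Their unipotent radicals generate $G(V)$. Each radical is generated by its intersections with the two given subgroups.
\end{proof}

The Curtis--Steinberg--Tits theorem \cite[Theorem 2.9.3]{GLS} says that a simply connected group of twisted rank at least $3$ is the universal completion of the amalgam of the subgroups $\langle L_i,L_j\rangle$, where the $L_i$ are the fundamental rank one subgroups. We need it in the following form.

\begin{lemma}\label{glue}
Let $V=U_0\perp U_1\perp U_2\perp U_3$, where $U_0$ is large and $U_1,U_2,U_3$ are nonzero and hyperbolic. For $a=1,2,3$, let $W_a$ be the sum of the summands other than $U_a$. Let $\psi_a:\tG(W_a)\to H$ be homomorphisms such that $\psi_a$ and $\psi_b$ agree on $\tG(W_a\cap W_b)$ for all $a,b$. Then the $\psi_a$ extend to a homomorphism $\tG(V)\to H$.
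\end{lemma}

\begin{proof}
Decompose each $U_a$ into hyperbolic planes and, for $U_0$, an anisotropic part. Order the planes as follows: those of $U_1$, a plane $P$ of $U_0$, those of $U_2$, another plane of $U_0$, those of $U_3$, and the remaining planes of $U_0$. This determines fundamental subgroups $L_i$. Each is supported on two consecutive planes and the anisotropic part, and so involves at most one of $U_1,U_2,U_3$. Hence each $\langle L_i,L_j\rangle$ lies in some $\tG(W_a)$. The $\psi_a$ therefore define a homomorphism on the amalgam, and it extends to a homomorphism $\phi$ on $\tG(V)$.

The group $\tG(W_1)$ is generated by the $L_i$ that it contains, so $\phi$ extends $\psi_1$. For $a=2,3$, the group $\tG(W_a)$ is generated by $\tG(W_1\cap W_a)$ and the $L_i$ supported on $U_1\perp P$. So $\phi$ extends $\psi_a$ as well.
\end{proof}

We will also use the fact that two homomorphisms from a perfect group to a group $A$ are equal if they agree modulo $Z(A)$.

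\section{Three Relations}\label{three}

In this section $H$ is a quotient of $F$ in which $\sigma$ commutes with $t_3$ and $t_4$. Since $\sigma_3=t_3t_4^{-1}$, this says that $\sigma$ commutes with $K_3$.

We say that $a$ and $b$ \emph{braid} if $aba=bab$. Then $b^{-1}ab=aba^{-1}$ and $bab^{-1}=a^{-1}ba$. Consequently:
\begin{equation}\label{trick}
\parbox{0.8\textwidth}{if $a$ and $b$ braid, and $g$ commutes with $a$ and with one of $b^{-1}ab$, $bab^{-1}$, then $g$ commutes with $b$.}
\end{equation}
We say that $H$ has \emph{range} $d$ if $x_i$ and $x_j$ commute whenever $2\le|i-j|\le d$. By conjugation with powers of $t$, it is enough to check one pair at each distance.

\subsection{A braid group}

\begin{lemma}\label{basic}
\begin{enumerate}
\item The elements $x_i$ and $x_{i+1}$ braid, and $H$ has range $2$.
\item Suppose that $H$ has range $d\ge2$. Then $\sigma_j=x_{j-1}$ for $j\le d+1$, and $\sigma_j$ commutes with $K_{j+2}$ for $j\le d-1$.
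\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sigma_2=x_1$ and $t=x_0x_1t_3$. Since $t_3$ commutes with $x_0$, we get $x_1=tx_0t^{-1}=x_0x_1x_0x_1^{-1}x_0^{-1}$, which is the braid relation. Also $\sigma_3=x_0^{-1}x_2x_0$ commutes with $x_0$, and hence so does $x_2$. This proves (1).

Let $j\le d$, and suppose that $\sigma_i=x_{i-1}$ for $i\le j$. Then $t_j=(x_0\cdots x_{j-2})^{-1}t$. Since $x_j$ commutes with $x_0,\dots,x_{j-2}$, it follows that $\sigma_{j+1}=t_jx_{j-1}t_j^{-1}=x_j$. This gives the first part of (2).

Now let $j\le d-1$. Then $\sigma_{j+2}=x_{j+1}$ commutes with $\sigma_j=x_{j-1}$. Moreover $t_{j+2}=(x_0\cdots x_j)^{-1}t$, so
$$t_{j+2}\,x_{j-1}\,t_{j+2}^{-1}=x_j^{-1}x_{j-1}^{-1}x_jx_{j-1}x_j=x_{j-1}.\qedhere$$
\end{proof}

The next lemma shows that one commutation relation gives any prescribed range.

\begin{lemma}\label{range}
Let $N\ge3$, let $\omega\in K_N$, and put $w=\omega\,\sigma_{N-1}\sigma_{N-2}\cdots\sigma_2$. If $t^2wt^{-2}$ commutes with $\sigma$, then $H$ has range $N$.
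\end{lemma}

\begin{proof}
By hypothesis $x_{-2}$ commutes with $w$. Suppose that $H$ has range $j+1$, where $1\le j\le N-2$. We show that it has range $j+2$.

By Lemma \ref{basic}, $x_{-2}$ commutes with $\sigma_1=x_0,\dots,\sigma_j=x_{j-1}$. So it commutes with $w_j=\omega\,\sigma_{N-1}\cdots\sigma_{j+1}$, and hence with $w_j^{-1}\sigma_jw_j$. All factors of $w_j$ but the last lie in $K_{j+2}$, which commutes with $\sigma_j$. Therefore $w_j^{-1}\sigma_jw_j=\sigma_{j+1}^{-1}\sigma_j\sigma_{j+1}$. By \eqref{trick}, $x_{-2}$ commutes with $\sigma_{j+1}=x_j$.
\end{proof}

\subsection{Separating relations}
For $\rho\in K_N$ and $1\le i\le N$, put
$$\rho^{(i)}=\beta_i\,\rho\,\beta_i^{-1},\qquad\text{where }\beta_i=\sigma_i\sigma_{i+1}\cdots\sigma_{N-1}\text{ and }\beta_N=1.$$
Thus $\rho^{(i)}\in K_i$ and $\rho^{(i)}=\sigma_i\rho^{(i+1)}\sigma_i^{-1}$.

\begin{lemma}\label{separate}
Suppose that $H$ has range $N$. Let $\rho_3,\dots,\rho_N\in K_N$, and suppose that $\rho_3^{(3)}\rho_4^{(4)}\cdots\rho_N^{(N)}$ commutes with $\sigma_3,\dots,\sigma_{N-1}$. Then $\rho_i^{(N-1)}\rho_{i+1}$ commutes with $\sigma_{N-1}$ for $3\le i\le N-1$.
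\end{lemma}

\begin{proof}
The elements $\sigma_1,\dots,\sigma_{N-1}$ satisfy the relations of the braid group, and $K_N$ commutes with $\sigma_1,\dots,\sigma_{N-2}$. Now $\beta_i\sigma_l\beta_i^{-1}$ equals $\sigma_l$ for $l\le i-2$, and equals $\sigma_{l+1}$ for $i\le l\le N-2$. So for $\rho\in K_N$, the element $\rho^{(i)}$ commutes with every $\sigma_l$ with $l\le N-1$ and $l\ne i-1,i$.

In particular $\sigma_i$ commutes with all factors of the given product other than the $i$th and the $(i+1)$st. Hence it commutes with $\rho_i^{(i)}\rho_{i+1}^{(i+1)}$.

For $l\le N-2$ and $\rho,\rho'\in K_N$, conjugation by $\sigma_{l+1}\sigma_l$ takes the triple $(\sigma_{l+1},\rho^{(l+1)},\rho'^{(l+2)})$ to $(\sigma_l,\rho^{(l)},\rho'^{(l+1)})$. So whether $\sigma_l$ commutes with $\rho^{(l)}\rho'^{(l+1)}$ does not depend on $l$. Take $l=i$ and $l=N-1$.
\end{proof}

\subsection{The presentation}\label{presentation}
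Fix positive integers $N$ and $\nu$, and a finite set $\mathcal R\subset K_N$ of words that contains $t_N^\nu$. Let $R_1,\dots,R_k$ be the words
$$g^{-1}Rg,\qquad R\in\mathcal R,\quad g=t_N^{\,l}\sigma_N^{\epsilon},\quad 0\le l<\nu,\quad \epsilon\in\{0,1\}.$$
So $k\le2\nu|\mathcal R|$. Assume that $N\ge2k+4$. Given words $\rho,\rho'\in K_N$, put
$$\rho_{2i+3}=\rho R_i\ \ (1\le i\le k),\qquad\rho_N=\rho',$$
and put $\rho_i=\rho$ for the remaining $i$ with $3\le i\le N-1$. Let
$$T=\rho_3^{(3)}\rho_4^{(4)}\cdots\rho_N^{(N)}\in K_3.$$
Given also integers $m,m'$ and a word $\omega\in K_N$, let $\Gamma$ be the group generated by $\sigma$ and $t$ subject to
\begin{align}
(\sigma t_3)^m&=\sigma,\label{R1}\\
(\sigma t_4)^{m'}&=\sigma,\label{R2}\\
t^2\,\omega\,\sigma_{N-1}\cdots\sigma_2\,t^{-2}&=T\,\sigma_{N+1}\cdots\sigma_4.\label{R3}
\end{align}

\begin{proposition}\label{central}
In $\Gamma$, the element $\sigma$ commutes with $K_3$, and $\Gamma$ has range $N$. If $\Gamma$ is perfect, then every word in $\mathcal R$ is central in $\Gamma$.
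\end{proposition}

\begin{proof}
By \eqref{R1} and \eqref{R2}, $\sigma$ commutes with $t_3$ and $t_4$. The right side of \eqref{R3} lies in $K_3$, so Lemma \ref{range} shows that $\Gamma$ has range $N$.

By Lemma \ref{basic}, $t^2\sigma_jt^{-2}=\sigma_{j+2}$ for $j\le N-1$. Thus \eqref{R3} reduces to $T=t^2\omega t^{-2}$. As $\omega$ commutes with $\sigma_1,\dots,\sigma_{N-2}$, it follows that $T$ commutes with $\sigma_3,\dots,\sigma_N$.

Apply Lemma \ref{separate} to the pairs $(\rho_3,\rho_4)=(\rho,\rho)$ and $(\rho_{2i+2},\rho_{2i+3})=(\rho,\rho R_i)$. It shows that $\sigma_{N-1}$ commutes with $\rho^{(N-1)}\rho$ and with $\rho^{(N-1)}\rho R_i$. So $\sigma_{N-1}$ commutes with each $R_i$.

Let $R\in\mathcal R$ and $0\le l<\nu$. Then $t_N^{-l}Rt_N^{l}$ commutes with $\sigma_{N-1}$ and with $\sigma_N\sigma_{N-1}\sigma_N^{-1}$, and so with $\sigma_N$ by \eqref{trick}. Hence $R$ commutes with
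$$\sigma_1,\dots,\sigma_{N-1}\qquad\text{and}\qquad t_N^{\,l}\sigma_Nt_N^{-l}\quad(0\le l<\nu).$$
Taking $R=t_N^\nu$, we see that $t_N^\nu$ is central. So every $R\in\mathcal R$ centralizes $\Gamma_0=\langle\sigma_1,\dots,\sigma_{N-1},K^0\rangle$, where $K^0$ is the normal closure of $\sigma_N$ in $K_N$.

Finally, $t_{N+1}$ normalizes $K^0$ and commutes with $\sigma_1,\dots,\sigma_{N-1}$, and $\Gamma=\langle\Gamma_0,t_{N+1}\rangle$. So $\Gamma_0$ is normal with cyclic quotient. If $\Gamma$ is perfect, then $\Gamma_0=\Gamma$.
\end{proof}

\section{Generators}\label{generators}

We now look for $\sigma$ and $t$ inside a classical group. In order to satisfy \eqref{R1} and \eqref{R2}, we make $\sigma$ a $2$-element and give $t_3$ and $t_4$ odd order.

\subsection{Standard pairs}
Let $X$ and $Y$ be spaces of the same type with $Y$ large, and put $E=X\perp Y$. By Lemma \ref{quoted}, choose $2$-elements $h_1,h_3,h_5$ that generate $G(E)$. Put
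$$h_2=h_1^{-1},\qquad h_4=h_3^{-1},\qquad h_6=h_5^{-1},\qquad h_7=h_8=1.$$
Let $u<v$ be odd, and let
$$V=X_1\perp\dots\perp X_u\perp Y_1\perp\dots\perp Y_v$$
be a sum of copies of $X$ and $Y$. Let $t$ shift the $X_i$ cyclically and the $Y_i$ cyclically. For $i\le u$ call $E_i=X_i\perp Y_i$ a \emph{cell}, and write $e_i\in E_i$ for the copy of $e\in E$. Thus $te_i=e_{i+1}$ for $i<u$.

Choose \emph{positions} $2\le d_1<\dots<d_8$, and put $d_9=u$. We require the \emph{gaps} $d_{a+1}-d_a$, for $1\le a\le8$, to be at least $3$. Define $\sigma$ by
$$\sigma e_{d_a}=e_{d_a+1},\qquad\sigma e_{d_a+1}=(h_ae)_{d_a}\qquad(1\le a\le8),$$
with $\sigma$ trivial on all other summands. We call $(\sigma,t)$ a \emph{standard pair} on $V$, with \emph{lengths} $u,v$.

Both elements lie in $G(V)$. Indeed, $t$ induces an even permutation on each family of summands. The element $\sigma$ is a product of eight conjugate involutions of $I(V)$ and of elements of the groups $G(E_i)$. Note that $\sigma$ is a $2$-element and that $t$ has order $\mathrm{lcm}(u,v)$.

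\begin{lemma}\label{reduce}
Let $(\sigma,t)$ be a standard pair whose gaps are all at least $4$. Let $V_1=E_{d_1}\perp\dots\perp E_{d_8}$, and let $V^{(2)}$ be the sum of the other summands. Then $\sigma_2$ and $t_2$ act trivially on $V_1$, and they form a standard pair on $V^{(2)}$. Its lengths are $u-8$ and $v-8$, and its positions are $d_a-(a-1)$. In particular every gap decreases by $1$.
\end{lemma}

\begin{proof}
The element $t_2=\sigma^{-1}t$ fixes $e_{d_a}$ and sends $e_{d_a-1}$ to $(h_a^{-1}e)_{d_a+1}$. On all other summands it agrees with $t$.

For $a$ odd and $d_a<i<d_{a+1}$, change the identification of $E_i$ with $E$ by replacing $e_i$ with $(h_a^{-1}e)_i$. Since $h_{a+1}=h_a^{-1}$, the element $t_2$ then acts on $V^{(2)}$ as the plain shift of the remaining summands.

The element $\sigma_2=t\sigma t^{-1}$ is given by the same formulas as $\sigma$, with $d_a+1$ in place of $d_a$. The new identifications do not alter these formulas, because $h_a$ commutes with itself. Now renumber the remaining summands.
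\end{proof}

\begin{lemma}\label{generate}
Let $c=2^{11}$. Let $(\sigma,t)$ be a standard pair with coprime lengths, with $u\ge2^{12}$, and with positions $d_a=c+2^{a+2}$. Then $\langle\sigma,t\rangle=G(V)$.
\end{lemma}

\begin{proof}
Put $g_a=t^{-2^{a+2}}\sigma\,t^{2^{a+2}}$. This acts like $\sigma$, but at the positions $c+2^{b+2}-2^{a+2}$ for $1\le b\le8$. For $b\ne a$, the numbers $2^{b+2}-2^{a+2}$ are nonzero multiples of $8$, and they are distinct for distinct ordered pairs $(a,b)$. So all the $g_a$ preserve $E_c\perp E_{c+1}$, and outside this subspace they move pairwise disjoint sets of cells.

The elements $g_ag_7^{-1}$ and $g_ag_8^{-1}$ act as $h_a$ on $E_c$ and trivially on $E_{c+1}$. Choose $a,b\in\{1,3,5\}$ such that $[h_a,h_b]$ is not central in $G(E)$. Then $[g_ag_7^{-1},g_bg_8^{-1}]$ acts as $[h_a,h_b]$ on $E_c$ and trivially on all other summands. Its conjugates under $\langle g_1g_7^{-1},g_3g_7^{-1},g_5g_7^{-1}\rangle$ generate $G(E_c)$.

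Since $(u,v)=1$, conjugating by powers of $t$ gives $G(X_i\perp Y_j)$ for all $i$ and $j$. By Lemma \ref{overlap} with $U_0=Y_j$, we obtain $G(X_1\perp\dots\perp X_u\perp Y_j)$ for each $j$. The same lemma with $U_0=X_1\perp\dots\perp X_u$ then gives $G(V)$.
\end{proof}

\subsection{Choice of parameters}

\begin{proposition}\label{model}
There is an absolute constant $\nu_0$ with the following property. Let $V$ be a space of sufficiently large dimension $n$. Then there are an integer $N$, tending to infinity with $n$ independently of the field, a pair $\sigma,t\in G(V)$, and a decomposition
$$V=V_1\perp\dots\perp V_{N+1}\perp V^{(N+2)}$$
such that the following hold, where $V^{(j)}=V_j\perp\dots\perp V_{N+1}\perp V^{(N+2)}$.
\begin{enumerate}
\item The $V_j$ are nonzero and hyperbolic. The space $V^{(N+2)}$ is large, and has an orthogonal summand $V'$ isometric to $V_N$.
\item $K_j=G(V^{(j)})$ for $j\le N+1$.
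\item For $j\le N$, the element $\sigma_j$ interchanges $V_j$ and $V_{j+1}$ and is trivial on the other summands. Also, $\sigma$ commutes with $K_3$, and $\langle\sigma,t\rangle$ has range $N$.
\item $t^2K_Nt^{-2}=G(V_1\perp V_2\perp V^{(N+2)})$.
\item $\sigma$ is a $2$-element, and $t_N$ has order at most $\nu_0$. The orders of $t_3$ and $t_4$ are odd, and no prime divisor of $n$ divides both of them.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X$ be hyperbolic of dimension $4$. Let $Y$ be Witt equivalent to $V$, of dimension $\eta$, where $16\le\eta\le23$ and $\eta\equiv n+4\pmod8$. Let $P$ be the odd part of $(3\eta+8)(\eta+6)$. Take the least $v$ such that
$$v\equiv1\pmod8,\qquad v\equiv32\pmod P,\qquad(4+\eta)v>n.$$
Put $u=(n-\eta v)/4$, which is an odd integer. The difference $\delta=v-u$ is positive and bounded by an absolute constant. The sum of $u$ copies of $X$ and $v$ copies of $Y$ has the dimension and Witt class of $V$, so we identify it with $V$.

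Choose $u_0\equiv u\pmod8$, coprime to $\delta$, with $2^{12}\le u_0<2^{12}+8\delta$. Put $N=(u-u_0)/8$. Let $(\sigma,t)$ be the standard pair with lengths $u,v$ and positions
$$d_a=2^{11}+2^{a+2}+(a-1)N.$$
All gaps are at least $N+8$, so Lemma \ref{reduce} can be applied $N+1$ times. Let $V_j$ be the sum of the eight cells $E_{d_a+j-1}$, and let $V^{(N+2)}$ be the sum of the remaining summands. For $j\le N+2$, the pair $(\sigma_j,t_j)$ is trivial on $V_1,\dots,V_{j-1}$ and is standard on $V^{(j)}$, with lengths $u-8(j-1)$ and $v-8(j-1)$.

Assertion (1) holds with $V'=E_1\perp\dots\perp E_8$. The first two claims in (3) follow from the description just given. The claim about the range holds because $x_i$ moves only the cells $E_{d_a+i}$ and $E_{d_a+i+1}$, for $0\le i\le N$.

The pair $(\sigma_{N+1},t_{N+1})$ has the coprime lengths $u_0$ and $u_0+\delta$, and it satisfies the hypotheses of Lemma \ref{generate}. So $K_{N+1}=G(V^{(N+1)})$. If $j\le N$ and $K_{j+1}=G(V^{(j+1)})$, then $K_j$ also contains $\sigma_jK_{j+1}\sigma_j^{-1}=G(V_j\perp V^{(j+2)})$. Thus (2) follows from Lemma \ref{overlap} by downward induction. Since $t^2V_j=V_{j+2}$ for $j\le N-1$, we get (4).

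The order of $t_N$ is $\mathrm{lcm}(u_0+8,u_0+\delta+8)$, which is bounded. The orders of $t_3$ and $t_4$ are $\mathrm{lcm}(u-16,v-16)$ and $\mathrm{lcm}(u-24,v-24)$, and these are odd. Suppose that a prime $\ell$ divides both of them and also divides $n=4u+\eta v$. Since $\ell$ is odd, there are two possibilities.
\begin{itemize}
\item $u\equiv16$ and $v\equiv24\pmod\ell$. Then $\ell$ divides $8(3\eta+8)$.
\item $u\equiv24$ and $v\equiv16\pmod\ell$. Then $\ell$ divides $16(\eta+6)$.
\end{itemize}
In either case $\ell$ divides $P$, so $v\equiv32\pmod\ell$. Hence $\ell$ divides $8$ or $16$, a contradiction. This proves (5).
\end{proof}

\section{Proof of Theorem A}\label{proof}

A quasisimple group of Lie type of large rank has the form $\tG(V)/Z_0$, where $V$ is a space of large dimension and $Z_0$ is central. Its Schur multiplier is $Z_0$. So Theorem A is equivalent to the following statement.

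\begin{proposition}\label{main}
If $\dim V$ is sufficiently large and $z\in Z(\tG(V))$, then $\tG(V)/\langle z\rangle$ has a presentation with $2$ generators and $3$ relations.
\end{proposition}

Write $G=G(V)$, $\tG=\tG(V)$, $Z=Z(\tG)$ and $S=\tG/Z$. Let $\zeta$ be the scalar that is the image of $z$ in $G$. Take $N,\sigma,t$ from Proposition \ref{model}. We will choose the data of \S\ref{presentation} so that $\Gamma\cong\tG/\langle z\rangle$.

\subsection{The first two relations}
Let $\mu$ and $\mu'$ be the orders of $t_3$ and $t_4$ in $G$. By Proposition \ref{model}(5), no prime divisor of $|Z|$ divides both. Multiply $\mu$ by the odd prime divisors of $|Z|$ that divide neither. Then raise the result, and also $\mu'$, to a suitable power. We obtain multiples $m$ of $\mu$ and $m'$ of $\mu'$ such that:
\begin{itemize}
\item $m$ and $m'$ are congruent to $1$ modulo the order of $\sigma$;
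\item each odd prime divisor of $|Z|$ divides exactly one of $m$ and $m'$.
\end{itemize}
Since $\sigma$ commutes with $t_3$ and $t_4$, the relations \eqref{R1} and \eqref{R2} hold in $G$.

In the basis $\sigma,t_3$ of $F/[F,F]$, these two relators have coordinates $(m-1,m)$ and $(-1,m')$. The determinant $(m-1)m'+m$ is odd and is prime to every odd prime divisor of $|Z|$. So it is prime to $|Z|$.

Multiplying $\sigma$ and $t$ by central elements changes the values of the two relators through this matrix. This has two consequences. First, $\sigma$ and $t$ have lifts $\tilde\sigma,\tilde t\in\tG$ that satisfy \eqref{R1} and \eqref{R2}. Second:
\begin{equation}\label{unique}
\parbox{0.8\textwidth}{in a quotient of $\tG$, two solutions of \eqref{R1} and \eqref{R2} that agree modulo the image of $Z$ are equal.}
\end{equation}

\subsection{The third relation}
Let $\nu\le\nu_0$ be the order of $t_N$ in $G$. Let $\mathcal R$ consist of $t_N^\nu$ and at most $C$ defining relators for $G(V^{(N)})$ on the generators $\sigma_N,t_N$, as provided by Lemma \ref{quoted}. Then $k\le2\nu_0(C+1)$. So $N\ge2k+4$ once $\dim V$ is large enough.

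By Proposition \ref{model}(2), we may choose words $\rho,\rho'\in K_N$ with the following values in $G$:
\begin{itemize}
\item $\rho$ acts as $\zeta^{-1}$ on $V_N$ and as $\zeta$ on $V'$;
\item $\rho'$ acts as $\zeta^{-1}$ on $V_N\perp V_{N+1}$ and as $\zeta^2$ on $V'$;
\item both are trivial on the remaining summands.
\end{itemize}
These isometries are products of commutators in $I(V^{(N)})$, so they do lie in $G(V^{(N)})$.

Each $R_i$ is trivial in $G$. Also, $\beta_i$ maps $V_N$ onto $V_i$ and is trivial on $V^{(N+1)}$. Hence $T$ acts as $\zeta^{-1}$ on $V_3\perp\dots\perp V_{N+1}$, as a scalar on $V'$, and trivially elsewhere. By Proposition \ref{model}(4), $\zeta T\in t^2K_Nt^{-2}$ in $G$.

The group $G$ has range $N$, so in $G$ the left side of \eqref{R3} divided by the right side is $t^2\omega t^{-2}T^{-1}$. We can therefore choose $\omega\in K_N$ so that this quotient is $\zeta$.

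Now evaluate at $\tilde\sigma,\tilde t$. The image of $K_N$ in $\tG$ is a subgroup of the perfect group $\tG(V^{(N)})$ that maps onto $G(V^{(N)})$, so it is all of $\tG(V^{(N)})$. It thus contains the kernel of $\tG\to G$. Adjusting $\omega$, we may assume that the relator of \eqref{R3} takes the value $z$ in $\tG$.

Since $\tG(V^{(N)})$ is perfect, every coset of $[K_N,K_N]$ in the subgroup $K_N$ of $F$ contains a word that is trivial in $\tG$. Moreover, $\sigma_N$ and $t_N$ form a basis of $F/[F,F]$. So we may multiply $\omega$ by such a word and arrange that the relator of \eqref{R3} has coordinates $(0,1)$. The vectors $(0,1)$ and $(-1,m')$ generate $\mathbb Z^2$.

This completes the choice of $\Gamma$. It is perfect, and it maps onto $\tG/\langle z\rangle$ with $\sigma\mapsto\tilde\sigma$ and $t\mapsto\tilde t$.

\subsection{Gluing}
By Proposition \ref{central}, $\mathcal R$ generates a central subgroup of $\Gamma$. Let $\overline\Gamma$ be the quotient by this subgroup, and let $\pi:\overline\Gamma\to S$ be the natural map. Call a homomorphism from a subgroup of $\tG$ to $\overline\Gamma$ a \emph{lift} if its composite with $\pi$ is the natural map to $S$. In this subsection $K_j$ denotes a subgroup of $\overline\Gamma$.

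\begin{lemma}\label{lifts}
For $1\le j\le N+1$ there is a lift $\phi_j:\tG(V^{(j)})\to\overline\Gamma$ with image $K_j$.
\end{lemma}

\begin{proof}
The choice of $\mathcal R$ gives $\phi_N$. Its restriction is $\phi_{N+1}$, by Proposition \ref{model}(2). Let $j\le N-1$, and suppose that $\phi_{j+1}$ and $\phi_{j+2}$ have been found.

For $a=1,2,3$, let $W_a$ be obtained from $V^{(j)}$ by omitting $V_{j+a-1}$. Put
$$g_1=1,\qquad g_2=\sigma_j,\qquad g_3=\sigma_{j+1}\sigma_j.$$
Then $g_aV^{(j+1)}=W_a$. Conjugating $\phi_{j+1}$ by $g_a$, in both its domain and its range, gives a lift $\psi_a$ of $\tG(W_a)$ onto $A_a=g_aK_{j+1}g_a^{-1}$.

Next put $g_{12}=1$, $g_{13}=\sigma_{j+1}$ and $g_{23}=\sigma_j\sigma_{j+1}$. Then $g_{ab}V^{(j+2)}=W_a\cap W_b$. Conjugating $\phi_{j+2}$ gives a lift $\psi_{ab}$ of $\tG(W_a\cap W_b)$ onto $B_{ab}=g_{ab}K_{j+2}g_{ab}^{-1}$.

We claim that $B_{ab}\le A_a\cap A_b$. The inclusion in $A_a$ holds because $g_a^{-1}g_{ab}\in K_{j+1}$. For $A_b$, recall that $\sigma_j$ centralizes $K_{j+2}$ and braids with $\sigma_{j+1}$. Therefore
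$$g_{12}\sigma_j=g_2,\qquad g_{13}\sigma_j=g_3,\qquad g_{23}\sigma_j=g_3\sigma_{j+1},$$
and these equations give the claim.

The kernel of $\pi$ on $A_a$ is central in $A_a$, since $A_a$ is the image of a lift. Both $\psi_{ab}$ and the restriction of $\psi_a$ are lifts of the perfect group $\tG(W_a\cap W_b)$ into $A_a$. So they are equal. The same holds for $\psi_b$.

By Lemma \ref{glue}, the $\psi_a$ extend to a homomorphism $\phi_j$ on $\tG(V^{(j)})$. The three groups $\tG(W_a)$ generate its domain. So $\phi_j$ is a lift, and its image is $\langle A_1,A_2,A_3\rangle\le K_j$. This image contains $K_{j+1}$ and $g_3\sigma_{j+1}g_3^{-1}=\sigma_j$, so it equals $K_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
By Lemma \ref{lifts} with $j=1$, the group $\overline\Gamma$ is a central extension of $S$. So the kernel of $\Gamma\to S$ lies in the second center of $\Gamma$, which is the center because $\Gamma$ is perfect. Hence there is a surjection $\theta:\tG\to\Gamma$ compatible with the maps to $S$.

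By \eqref{unique}, $\theta(\tilde\sigma)=\sigma$ and $\theta(\tilde t)=t$. Relation \eqref{R3} now gives $\theta(z)=1$. So $\theta$ induces an inverse to the map $\Gamma\to\tG/\langle z\rangle$.
\end{proof}

\section{Minimal Presentations}\label{last}

\begin{proof}[Proof of Theorems B and C]
The center of $\tG(V)$ is cyclic unless $\tG(V)=\mathrm{Spin}^+(4k,q)$ with $q$ odd, in which case it is elementary abelian of order $4$. So the only groups not covered by Theorem A are the simple groups $\POm^+(4k,q)$ with $q$ odd.

Such a group is the quotient of $\Omega^+(4k,q)$ by a central subgroup of order $2$. The group $\Omega^+(4k,q)$ has cyclic multiplier, so Theorem A applies to it. Adding one relation gives a presentation of $\POm^+(4k,q)$ with $2$ generators and $4$ relations.

In every case, then, $G$ has a presentation with $2$ generators and $\max\{3,2+d(M(G))\}$ relations. Since $d(G)=2$, both theorems follow from \eqref{lower}.
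\end{proof}

Theorem C shows that, for these groups, cohomology predicts the number of discrete relations exactly whenever the multiplier is nontrivial. This cannot be taken for granted: infinite groups can have presentations with a relation gap \cite{BBMN}. As far as we know, whether $r(G)=\hat r(G)$ for every finite group remains open.

In large rank, one relation now separates the known bound from Wilson's conjecture. Our argument uses the first two relations together before it can extract anything from the third, and we do not see how to dispense with either of them.

\begin{question}
Does $\tG(V)$ have a presentation with $2$ generators and $2$ relations when $\dim V$ is large?
\end{question}

The method also needs a long chain of centralizers, which a group of bounded rank does not have.

\begin{question}
Does Theorem A hold for the groups of a fixed Lie type over all sufficiently large fields?
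\end{question}

\end{document}
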